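# A power lower bound for resonances of real weight on hyperbolic surfaces with cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fractal Weyl conjecture predicts about $T^{1+\delta}$ resonances up to height $T$ in a vertical strip, for a hyperbolic surface of infinite area whose limit set has dimension $\delta$. The known general lower bound is less than linear in $T$. For almost every infinite-area surface with a cusp and almost every real weight, we show that the Selberg zeta function has more than $T^{5/4}(\log T)^{-5}$ distinct zeros up to height $T$ in a fixed strip, for arbitrarily large $T$. On average over the surface and the weight, this holds for all large $T$. Each of these zeros carries a period function and a resonant Maass form. The proof makes the weight, the surface and the spectral parameter complex simultaneously, in such a way that the transfer operator nearly decouples.

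## 1. Introduction

A suitable coding of the geodesic flow on a hyperbolic surface produces transfer operators whose Fredholm determinant is the Selberg zeta function. Their eigenfunctions with eigenvalue $1$, the period functions, correspond to automorphic forms. For the modular surface this goes back to Mayer [Ma] and Lewis–Zagier [LZ], and for Hecke triangle surfaces of infinite area see [BP]. Bruggeman, Choie and Pohl [BCP] extended the correspondence for the modular group to all real weights. Here we use the weight as a variable, in order to find out how often period functions exist when the area is infinite.

For such surfaces the *fractal Weyl conjecture* [LSZ, GLZ] predicts about $T^{1+\delta}$ zeros of the zeta function up to height $T$ in a sufficiently wide vertical strip. Here $\delta$ is the dimension of the limit set. The upper bound was proved for convex cocompact surfaces in [Zw, GLZ] and announced for Hecke triangle groups in [NPS]. Recent refinements are in [Cu, So].

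Much less is known from below. Guillopé and Zworski [GZ] obtained $\Omega(T^{1-\epsilon})$ resonances in a strip depending on $\epsilon$. Jakobson and Naud [JN] proved $\Omega$-results for a weighted local density of resonances, which are of power size only for arithmetic groups. We obtain the exponent $5/4$ for generic surfaces with cusps and generic weight.

To state the results, let $\Gamma\subset G=\mathrm{PSL}_2(\mathbb R)$ be a finitely generated non-elementary Fuchsian group. We assume that $X=\Gamma\backslash\mathfrak H$ has infinite area and at least one cusp, so that $\frac12<\delta<1$. We allow elliptic elements of order $2$, but no others. This covers all torsion-free groups with these properties, and the Hecke triangle groups of cusp width $w>2$. Let $\mathcal T$ be the Teichmüller space of $X$, with variable funnel lengths and with a smooth positive measure.

Let $\tilde\Gamma$ be the inverse image of $\Gamma$ in the universal covering group $\tilde G$. Let $\zeta$ be the central element that rotates tangent vectors by $2\pi$. A *multiplier system of weight* $\kappa\in\mathbb R$ is a finite-dimensional unitary representation $\chi$ of $\tilde\Gamma$ with $\chi(\zeta)=e^{\pi i\kappa}$. A hyperbolic or parabolic element $\gamma\in\Gamma$ has a unique lift $\tilde\gamma$ that lies on a one-parameter subgroup. The Selberg zeta function is the meromorphic continuation of
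$$Z_X(s,\chi)=\prod_{[\gamma]}\prod_{m\ge0}\det\bigl(1-\chi(\tilde\gamma)e^{-(s+m)\ell(\gamma)}\bigr),$$
where $[\gamma]$ runs over the primitive hyperbolic conjugacy classes.

In §2.2 we construct a homomorphism $\Psi\colon\tilde\Gamma\to\mathbb Z$ with $\Psi(\zeta)=2$ that vanishes on the lifts of parabolic elements. We fix any multiplier system $\chi$, for instance the trivial one, and put
$$\chi_k=e^{\pi ik\Psi/2}\chi\qquad(k\in\mathbb R/4\mathbb Z).$$
This raises the weight by $k$ and leaves the monodromy at the cusps unchanged. We count zeros *without* multiplicity:
$$\mathcal N_{X,k}(\sigma,T)=\#\{s: Z_X(s,\chi_k)=0,\ \operatorname{Re}s>-\sigma,\ 0<\operatorname{Im}s<T\}.$$

**Theorem A.** *For almost every $(X,k)\in\mathcal T\times\mathbb R/4\mathbb Z$ there is $\sigma>0$ such that*
$$\limsup_{T\to\infty}\frac{\mathcal N_{X,k}(\sigma,T)}{T^{5/4}(\log T)^{-5}}=\infty.\tag{1.1}$$
*More precisely, for almost every $X$ and every $\sigma>0$, the proportion of $k\in\mathbb R/4\mathbb Z$ satisfying (1.1) is at least $\sigma/(1+\sigma)$.*

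On average the bound holds at every large height.

**Theorem B.** *For every non-empty open set $\mathcal U\subset\mathcal T$, every $\sigma>0$ and all large $T$,*
$$\int_{\mathcal U}\int_0^4\mathcal N_{X,k}(\sigma,T)\,dk\,dX\gg T^{5/4}(\log T)^{-17/4}.$$

In weight zero the non-real zeros are the non-real poles of the resolvent [BJP, DP]. In real weight we use the word resonance in the sense of the next statement, whose terms are explained in §§2.3–2.4.

**Theorem C.** *If $s\notin\mathbb R$ is a zero of $Z_X(\cdot,\chi)$, then there are a non-zero period function and a non-zero resonant Maass form with spectral parameter $s$ and multiplier system $\chi$.*

These results do not settle the fractal Weyl conjecture. The exponent $5/4$ is smaller than $1+\delta$, and we obtain nothing for a prescribed weight such as zero.

We explain the method for the Hecke triangle groups. The transfer operator is
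$$f\longmapsto\sum_{a\in\mathbb Z\setminus\{0\}}e^{-\pi ik\operatorname{sgn}(a)/2}\bigl((z+aw)^2\bigr)^{-s}f\Bigl(\frac{-1}{z+aw}\Bigr).$$
We move $(s,w,k)$ along a complex curve with $\operatorname{Im}s\asymp T$. The imaginary part of $w$ damps all closed geodesics. The imaginary part of $k$ cancels the main part of this damping for positive digits $a$, and doubles it for negative ones. This is where the weight is needed.

What remains forces consecutive digits $a,b$ to lie close to a hyperbola $ab=N$, with $N$ slightly less than $T^{1/2}$. Most digits then determine their neighbours. The operator splits, up to a very small error, into about $T^{1/4}$ blocks, and many of these have an explicit zero. Subharmonicity carries the number of zeros back to real $w$ and $k$.

Obtaining lower bounds by complexifying a parameter is an idea of Herman [He]. It was introduced into resonance counting by Christiansen [Ch]; see also [BCHP, BN]. Our deformations of $X$ are variants of Thurston's strip deformations [DGK]. The norm in §5 is built from a sub-action, as in ergodic optimization [Je].

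The article is organized as follows. Section 2 sets up the transfer operator and proves Theorem C. Section 3 introduces the complex curve, and Section 4 estimates the contribution of each closed geodesic along it. In Section 5 we construct zeros at a complex parameter. In Section 6 we return to real parameters and prove Theorems A and B.

## 2. Transfer operators of real weight

### 2.1. Walls, tiles and letters

Remove the funnels of $X$ and fill in the cusps. The resulting surface with boundary retracts onto an embedded graph whose vertices are the cusps and the cone points, the latter of valence one. To obtain it, take any spine containing these points, with the cone points as ends, and contract edges.

Consider the arcs dual to the edges. For an edge ending in a cone point, take the arc from that point to the boundary. Realize the arcs as geodesics perpendicular to the boundary and extend them through the funnels.

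Their lifts to $\mathfrak H$ are the *walls*. They have pairwise disjoint closures and cut $\mathfrak H$ into *tiles*. Each tile has one cusp. If that cusp is placed at $\infty$, the tile is the complement of a periodic row of disjoint half-discs.

A *state* is a $\Gamma$-orbit of walls with a direction of crossing. For each of the finitely many states $j$ we choose a representative $\omega_j$ and a *frame* $f_j\in G$. We require that $f_j^{-1}$ maps the half-plane in front of $\omega_j$ to $D_j\cap\mathfrak H$, for a bounded disc $D_j$.

A *letter* $e\colon j\to j'$ is a way of entering a tile through $\omega_j$ and leaving it through a different wall $\gamma_e\omega_{j'}$. We put $g_e=f_j^{-1}\gamma_ef_{j'}$, so that $g_e(\overline{D_{j'}})\subset D_j$. For a word $E=e_1\cdots e_n$ of consecutive letters let $g_E=g_{e_1}\cdots g_{e_n}$.

The tiles are the vertices of a tree. Hence the primitive hyperbolic conjugacy classes correspond bijectively to the primitive closed words up to rotation. Any two states are joined by a word. The periodicity of the tiles gives the following standard facts.

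**(F1)** The sets $g_e(D_{j'})$ lie in a fixed compact subset of $D_j$. The same holds for the inverse maps and the exteriors of the discs. So long words contract the discs exponentially, and their inverses contract the exteriors.

**(F2)** There are sizes $\|e\|\ge1$ with $|g_e'|\asymp\|e\|^{-2}$ on $D_{j'}$ and $\sum_e\|e\|^{-2}<\infty$.

**(F3)** The quotients $g_E''/g_E'$ are uniformly bounded.

*Choice of frames.* We single out one arc. Its one or two states are called *special*, and so are the letters between special states. For a special state we put the cusp behind the wall at $\infty$, with width $1$, and the cusp in front of it at $0$. For any other state we take $D_j$ to be the unit disc. We let $i\in\mathfrak H$ correspond to the same point of the wall for both directions of crossing (the elliptic point, if there is one).

The two frames of a special wall differ by $z\mapsto-\varepsilon_0/z$ for some $\varepsilon_0>0$. The frames of two special walls leaving the same tile differ by a translation. Therefore a special letter has the form
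$$g_e(z)=\frac{-\varepsilon_0}{z+a}.$$
We call $a$ the *value* of $e$ and take $\|e\|=|a|/\sqrt{\varepsilon_0}$.

From a special state there is exactly one letter of each non-zero integer value, and it leads to the reversed state. Any further special letters lead back to the same state, and their values fill a non-integral coset of $\mathbb Z$. Thus the set $\mathbb A$ of values is uniformly discrete. In both cases the map $-\varepsilon_0/(z+a)$ composed with itself belongs to a closed word, and so is hyperbolic. It follows that
$$\min_{a\in\mathbb A}|a|>2\sqrt{\varepsilon_0}.\tag{2.1}$$

### 2.2. Changing the weight

Place the cusp of a tile at $\infty$. Put $\psi(e)=1$ if the letter $e$ crosses the tile from left to right, and $\psi(e)=-1$ otherwise. For special letters, $\psi(e)=\operatorname{sgn}a$.

**Lemma 2.1.** *There is a homomorphism $\Psi\colon\tilde\Gamma\to\mathbb Z$ with $\Psi(\zeta)=2$ and $\Psi(\tilde\gamma)=0$ for parabolic $\gamma$. If $\gamma$ belongs to the closed word $e_1\cdots e_n$, then $\Psi(\tilde\gamma)=-\sum_\nu\psi(e_\nu)$.*

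*Proof.* Choose a $\Gamma$-invariant line field that is normal to the walls and, in each tile, is vertical near the cusp and nowhere horizontal. The angle from this field to a unit tangent vector lifts to a continuous function $\theta$ on $\tilde G$. For $\alpha\in\tilde\Gamma$ the difference $\theta(\alpha g)-\theta(g)$ is a constant $\pi\Psi(\alpha)\in\pi\mathbb Z$. This defines a homomorphism with the first two properties.

For hyperbolic $\gamma$, the number $\pi\Psi(\tilde\gamma)$ is the change of the angle along one period of the axis. The change across a tile is $-\pi\psi(e)$, plus the angle with the forward normal at the exit, minus that angle at the entrance. The last two terms cancel over a period. ∎

### 2.3. The determinant

The elements of $G$ that map $\overline{D_{j'}}\cap\mathbb R$ into $\mathbb R$ form a contractible neighbourhood of the identity. This determines a lift $\tilde g_e$ of $g_e$. Fix lifts $\tilde f_j$ and let $U(e)$ be the transpose of the unitary matrix $\chi(\tilde f_j\tilde g_e\tilde f_{j'}^{-1})$.

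On bounded holomorphic vector-valued functions on the disjoint union of the $D_j$ we define, for $\operatorname{Re}s>\frac12$ and $u\in\mathbb C$,
$$(\mathcal L_{s,u}f)(z)=\sum_{e\colon j\to j'}e^{u\psi(e)}g_e'(z)^s\,U(e)f(g_ez)\qquad(z\in D_{j'}).\tag{2.2}$$
This operator is nuclear of order zero, and
$$\operatorname{tr}\mathcal L_{s,u}^n=\sum_{E=e_1\cdots e_n\text{ closed}}\frac{e^{u\sum\psi(e_\nu)-s\ell(E)}}{1-e^{-\ell(E)}}\operatorname{tr}\bigl(U(e_n)\cdots U(e_1)\bigr).\tag{2.3}$$
Here $e^{-\ell(E)}$ is the derivative of $g_E$ at its attracting fixed point; see [Ma, BJ, FP].

For a closed word, the product of the $\tilde g_{e_\nu}$ has a fixed point on the universal cover of the circle. So it is the lift used in the definition of $Z_X$. With Lemma 2.1 we obtain
$$Z_X(s,\chi_k)=\det(1-\mathcal L_{s,-\pi ik/2}).\tag{2.4}$$

The letters form finitely many families under the parabolic stabilizers of the tiles. In each family we subtract a Taylor polynomial of $f$ at the cusp. The polynomial contributes Lerch transcendents, and the remainder converges further to the left. As in [Ma, FP] and [BCP, §5], this continues $\mathcal L_{s,u}$ and (2.4) meromorphically to $s\in\mathbb C$, with only real poles.

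The continuation depends continuously on $(X,k)$, so $\mathcal N_{X,k}(\sigma,T)$ is measurable. A *period function* for $\chi$ is a solution of $\mathcal L_{s,0}f=f$.

### 2.4. Resonant Maass forms

We use Iwasawa coordinates $(z,\theta)\in\mathfrak H\times\mathbb R$ on $\tilde G$, with $z=x+iy$, as in [BCP, §2.3]. A *resonant Maass form* for a multiplier system $\chi$ of weight $\kappa$ is a function $F$ of weight $\kappa$ on $\tilde G$ with the following properties.

- It has Casimir eigenvalue $s(1-s)$, and $F(\alpha g)=\chi(\alpha)F(g)$ for $\alpha\in\tilde\Gamma$.
- The function $y^{-s}F$ extends real-analytically across the ordinary set of $\Gamma$.
- Its Fourier expansions at the cusps contain only $y^{1-s}$ and the decaying Whittaker functions.

*Proof of Theorem C.* By (2.4), both $\mathcal L_{s,0}$ and its dual have the eigenvalue $1$. The first gives a period function.

View an eigenvector of the dual as a family $(\nu_j)$ of vector-valued functionals on scalar functions on the $D_j$. By (F1) they are carried by smaller discs $D_j'$. Consider the Poisson kernel
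$$p(g,t)=e^{i\kappa\theta}y^s(z-t)^{-s-\kappa/2}(\bar z-t)^{-s+\kappa/2},\qquad g=(z,\theta).$$
It satisfies $g_e'(t)^sp(g,g_et)=p(\tilde g_e^{-1}g,t)$. For a directed wall $\omega=\alpha\omega_j$ with $\alpha\in\tilde\Gamma$, put
$$F_\omega(g)=\chi(\alpha)\,\nu_j\bigl(p(\tilde f_j^{-1}\alpha^{-1}g,\cdot)\bigr).$$
This does not depend on the choice of $\alpha$. It is an eigenfunction on a neighbourhood of the closed half-plane behind $\omega$.

On each tile define $F=\sum F_\omega$, summed over the walls leaving the tile. The sum is understood by continuation in $s$ as in §2.3, with the $\nu_j$ held fixed. The eigenvalue equation says that $F=F_\omega+F_{\bar\omega}$ on both sides of a wall, where $\bar\omega$ is the reverse of $\omega$. So $F$ is an equivariant eigenfunction on all of $\tilde G$.

It inherits its behaviour at the ordinary set from $p$. For $\operatorname{Re}s>\frac12$, unfolding the sum over a tile expresses its Fourier terms by Fourier integrals of $p$ in $x$. These are multiples of $y^{1-s}$ or of decaying Whittaker functions, and this persists under the continuation.

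Suppose that $F=0$. Then $F_\omega$ and $-F_{\bar\omega}$ combine to an eigenfunction on all of $\mathfrak H$ that is $y^s$ times an analytic function near every boundary point. Each term of its polar Fourier expansion is a multiple of the hypergeometric solution that is regular at the centre. That solution contains $y^{1-s}$ with a coefficient proportional to $\Gamma(2s-1)/\Gamma(s+r)\Gamma(s+r')$, with $r,r'$ real. This coefficient is not zero, so $F_\omega=0$.

Letting $z$ tend to a large real number $x$ now gives $\nu_j((x-t)^{-2s})=0$. Expanding in $1/x$ shows that $\nu_j$ annihilates all polynomials. Hence all $\nu_j$ vanish, a contradiction. ∎

## 3. A complex curve of parameters

### 3.1. Deforming the surface

Let $M\ge1$ be a constant, to be fixed in §4.1. Put $M_j=1$ for special states and $M_j=M$ for the others. For small $\lambda\in\mathbb C$ we replace
$$g_e\quad\text{by}\quad e^{M_j\lambda}g_e\qquad(e\colon j\to j').\tag{3.1}$$
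From now on $g_e$, $\ell(E)$ and $\mathcal L_{s,u}$ refer to the deformed maps, with logarithms continued from $\lambda=0$. The facts (F1)–(F3) hold uniformly for small $|M\lambda|$, and (2.3) remains valid. A special letter of value $a$ now acts by
$$h_a(z)=\frac{-\varepsilon}{z+a},\qquad\varepsilon=\varepsilon_0e^\lambda.$$

For real $\lambda=x$, the rule (3.1) inserts a hyperbolic translation at each crossing of a wall, and its inverse at the opposite crossing. It therefore defines a deformation of $\Gamma$ that preserves parabolic elements, that is, a point $X^x\in\mathcal T$. Formula (2.4) for the deformed maps gives $Z_{X^x}$.

The frames can be chosen to depend smoothly on $X$, locally in $\mathcal T$. Then $(X,x)\mapsto X^x$ is smooth, and $X^0=X$.

### 3.2. The hyperbola

Let $T$ be large, and put
$$K=(\log T)^3,\qquad A=(T/K)^{1/4},\qquad H=A/\sqrt K.$$
By Chebyshev's estimates there are $\gg A^2/(\log A)^2$ products $pq$ of primes $p\in[A,\frac32A)$ and $q\in[\frac32A,2A]$, and they are all different. By the pigeonhole principle we can fix $N\in[A^2,3A^2]$ such that the set $\mathcal P$ of these products in $[N+H,N+2H]$ satisfies
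$$n_T:=\#\mathcal P\gg H(\log T)^{-2}=T^{1/4}(\log T)^{-17/4}.\tag{3.2}$$
Note that $T\asymp KN^2$.

### 3.3. Spectral parameter and weight

Let $\lambda=x+i\beta$ run through the half-disc $\mathbb D_\eta=\{|\lambda|\le\eta,\ \beta\ge0\}$, with $\eta$ small and independent of $T$. For $t\in[T,2T]$ and $k\in\mathbb R$ we define
$$s=\frac{it}{1+2\varepsilon/N},\qquad u=-\frac{\pi ik}2+s\Bigl(\log\frac N\varepsilon-\frac{2\varepsilon}N-\frac{3\varepsilon^2}{N^2}\Bigr).\tag{3.3}$$
Both are holomorphic in $\lambda$, and both are purely imaginary for real $\lambda$.

Write $s=\tau+it'$. Since $\operatorname{Re}\bigl(s(1+2\varepsilon/N)\bigr)=0$, we have
$$\tau N=-2\operatorname{Re}(s\varepsilon)=2t'\operatorname{Im}\varepsilon-2\tau\operatorname{Re}\varepsilon,\qquad t'\asymp T,\qquad\tau N\asymp\beta T.\tag{3.4}$$
In particular $0\le\tau\ll KN$.

We put $W_e(z)=e^{u\psi(e)}g_e'(z)^s$, and define $W_E(z)$ for words by the chain rule. For a closed word, its value at the attracting fixed point is
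$$W(E)=\exp\Bigl(u\sum_\nu\psi(e_\nu)-s\ell(E)\Bigr).$$
The positive constants $c,C$ below do not depend on $T$, $t$, $k$ or the words involved. The symbol $o(1)$ refers to $T\to\infty$.

## 4. The size of closed words

Let $E=e_1\cdots e_n$ be closed, with indices taken modulo $n$. The *position* $\nu$ lies between $e_\nu$ and $e_{\nu+1}$. It has a state $j_\nu$, and we abbreviate $M_\nu=M_{j_\nu}$.

Let $x_\nu\in D_{j_\nu}$ and $y_\nu\notin D_{j_\nu}$ be the attracting and the repelling fixed point of $g_{e_{\nu+1}\cdots e_{\nu+n}}$. If $e_\nu$ and $e_{\nu+1}$ are special, with values $a_\nu$ and $a_{\nu+1}$, put $m_\nu=a_\nu a_{\nu+1}$.

### 4.1. Variation of the length

Differentiating the trace of $g_E$ gives
$$\frac{d\ell(E)}{d\lambda}=-\sum_\nu M_\nu C_\nu,\qquad C_\nu=\frac{y_\nu+x_\nu}{y_\nu-x_\nu}.$$
Indeed, write the matrix at position $\nu$ as $\cosh(\ell/2)+\sinh(\ell/2)Q$ with $Q^2=1$. Inserting $z\mapsto e^\mu z$ at this position changes $\ell$ at the rate $Q_{11}=-C_\nu$. Consequently
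$$-\operatorname{Im}\ell(E)=\beta\sum_\nu M_\nu c_\nu,\qquad c_\nu=\int_0^1\operatorname{Re}C_\nu(x+i\beta r)\,dr.\tag{4.1}$$

Call $\nu$ *inner* if all positions within distance $d_0$ of $\nu$ have special states.

**Lemma 4.1.** *There are $d_0\ge3$, $c$ and $C$, independent of $M$, such that for small $|M\lambda|$:*

(a) *$|C_\nu|\le C$ for all $\nu$.*

(b) *$\operatorname{Re}C_\nu\ge c$ if $j_\nu$ is not special or if $\nu$ is inner.*

(c) *$\operatorname{Re}C_\nu\ge1+c/m_\nu$ if $\nu$ is inner and $a_\nu,a_{\nu+1}>0$.*

*Proof.* By (F1), $x_\nu$ stays in a compact subset of $D_{j_\nu}$. This gives (a). With $v_\nu=x_\nu/y_\nu$ we have
$$\operatorname{Re}C_\nu=\frac{1-|v_\nu|^2}{|1-v_\nu|^2},$$
which gives (b) when $D_{j_\nu}$ is the unit disc.

At special positions put $x_\nu'=\varepsilon/y_\nu$. Along special letters,
$$x_\nu=h_{a_{\nu+1}}(x_{\nu+1}),\qquad x_\nu'=h_{a_\nu}(x_{\nu-1}'),\qquad v_\nu=\frac{x_\nu x'_\nu}{\varepsilon}=\frac{\varepsilon}{(a_{\nu+1}+x_{\nu+1})(a_\nu+x'_{\nu-1})}.\tag{4.2}$$
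By (2.1) there is $\theta<1$ such that every $h_a$ maps $|z|\le|\varepsilon|^{1/2}$ into $|z|\le\theta|\varepsilon|^{1/2}$. Hence all images of $0$ lie in the smaller disc.

Fix $\theta'\in(\theta,1)$. For special $j$, the point $0$ lies in $D_j$ and $\infty$ lies in its exterior. So by (F1), for large $d_0$ and inner $\nu$, we have $|x_\mu|,|x'_\mu|\le\theta'|\varepsilon|^{1/2}$ whenever $|\mu-\nu|\le1$. Thus $|v_\nu|\le\theta'^2$, and (b) follows.

The points $x_\mu$ and $x_\mu'$ are bounded holomorphic functions of $\lambda$, real for real $\lambda$. Their imaginary parts are therefore $O(|M\lambda|)$. In case (c), formula (4.2) gives $|v_\nu|\asymp1/m_\nu$ and $\arg v_\nu=O(|M\lambda|)$. Now use $C_\nu=1+2v_\nu/(1-v_\nu)$. ∎

Each position that is not inner lies within distance $d_0$ of a non-special one. By (a) and (b) we can fix $M$ so large that, for all closed words,
$$\sum_{\nu\text{ not inner}}(M_\nu c_\nu-1)\ \ge\ \#\{\nu\text{ not inner}\}.\tag{4.3}$$
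One value of $M$ serves for a neighbourhood of $X$ in $\mathcal T$.

### 4.2. The main inequality

Call $\nu$ *large* if $e_\nu$ and $e_{\nu+1}$ are special, have positive values, and $m_\nu\ge N^{0.9}$. In that case put $r_\nu=N/m_\nu\le N^{0.1}$. Call $\nu$ *regular* if all positions within distance $d_0$ are large. Regular positions are inner. Let
$$\phi(r)=r-1-\log r\ge0.$$

**Proposition 4.2.** *Uniformly for $\lambda\in\mathbb D_\eta$ and closed words $E$ of length $n$,*
$$-\log|W(E)|\ \ge\ \frac\tau2\sum_{\nu\text{ regular}}\phi(r_\nu)+\tau\sum_{\nu\text{ not regular}}(1+\log\|e_\nu\|)-o(1)\,n.$$

*Proof.* Put $\bar\psi_\nu=\frac12(\psi(e_\nu)+\psi(e_{\nu+1}))$ and $b_\nu=-\log(\|e_\nu\|^2|g'_{e_\nu}(x_\nu)|)$. The numbers $b_\nu$ are bounded by (F2). By (4.1) we have $-\log|W(E)|=\sum_\nu q_\nu$, where
$$q_\nu=\tau\bigl(\log\|e_\nu\|+\log\|e_{\nu+1}\|+b_\nu\bigr)+t'\beta M_\nu c_\nu-\bar\psi_\nu\operatorname{Re}u.$$
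From (3.3),
$$\operatorname{Re}u=\tau\Bigl(\log\frac N{|\varepsilon|}-\frac{2\operatorname{Re}\varepsilon}N\Bigr)+t'\Bigl(\beta+\frac{2\operatorname{Im}\varepsilon}N+\frac{3\operatorname{Im}(\varepsilon^2)}{N^2}\Bigr)+O(\tau N^{-2}).\tag{4.4}$$

*Positions that are not regular.* By (3.4) and (4.4), $\operatorname{Re}u=t'\beta+O(\tau\log N)$. Hence
$$q_\nu\ge\tau\log\|e_\nu\|+t'\beta(M_\nu c_\nu-\bar\psi_\nu)-C\tau\log N.$$
At inner positions, Lemma 4.1 gives $c_\nu-\bar\psi_\nu\ge0$. If such a position is not large, then $c_\nu-\bar\psi_\nu\ge cN^{-0.9}$. This follows from (b) if one of the two values is negative, and from (c) otherwise.

Let $n'$ be the number of positions that are not regular. At least $n'/(2d_0+1)$ positions are not large. With (4.3) we get
$$\sum_{\nu\text{ not regular}}(M_\nu c_\nu-\bar\psi_\nu)\ge cN^{-0.9}n'.$$
Since $t'\beta\asymp\tau N$, it follows that
$$\sum_{\nu\text{ not regular}}q_\nu\ \ge\ \tau\sum_{\nu\text{ not regular}}\bigl(\log\|e_\nu\|+cN^{0.1}\bigr).\tag{4.5}$$

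*Regular positions.* The points $x_\mu$ and $x'_\mu$ are bounded, so (4.2) gives $x_\mu=O(1/a_{\mu+1})$ and $x'_\mu=O(1/a_\mu)$ for $\mu$ near $\nu$. Substituting this into (4.2) again yields
$$\frac{x_\nu}{a_\nu}=-\frac\varepsilon{m_\nu}+O(N^{-1.8}),\qquad v_\nu=\frac\varepsilon{m_\nu}\Bigl(1+\frac\varepsilon{m_{\nu-1}}+\frac\varepsilon{m_{\nu+1}}\Bigr)+O(N^{-2.7}).$$
Put $S_\nu=r_\nu(r_{\nu-1}+r_\nu+r_{\nu+1})$. Using $C_\nu=1+2v_\nu+2v_\nu^2+O(v_\nu^3)$ and integrating as in (4.1), we find
$$\beta c_\nu=\beta+\frac{2r_\nu\operatorname{Im}\varepsilon}N+\frac{S_\nu\operatorname{Im}(\varepsilon^2)}{N^2}+O(N^{-2.7}).$$
Moreover
$$\log\|e_\nu\|+\log\|e_{\nu+1}\|+b_\nu=\log\frac{m_\nu}{|\varepsilon|}-\frac{2r_\nu\operatorname{Re}\varepsilon}N+O(N^{-1.8}).$$
Both $TN^{-2.7}$ and $\tau N^{-1.8}$ tend to zero. After subtracting (4.4), the coefficient of $r_\nu-1$ is exactly $\tau$, by (3.4). Therefore
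$$q_\nu=\tau\phi(r_\nu)+O\bigl(\tau N^{-1}|S_\nu-3|\bigr)+o(1).$$

We have $|S_\nu-3|\le4N^{0.1}\sum_{|\mu-\nu|\le1}|r_\mu-1|$. For $0<r\le N^{0.1}$, distinguishing the cases $r\le2$ and $r>2$ shows that
$$CN^{-0.9}|r-1|\le\tfrac1{10}\min(\phi(r),1)+O(N^{-1.8}).$$
Thus
$$q_\nu\ge\tau\phi(r_\nu)-\frac\tau{10}\sum_{|\mu-\nu|\le1}\min(\phi(r_\mu),1)-o(1).$$
Sum this over the regular positions and add (4.5). The latter absorbs the terms in which $\mu$ is not regular. ∎

Put
$$\mathcal Z(\lambda,\xi)=\det(1-\mathcal L_{s+\xi,u}).$$

**Corollary 4.3.** *Let $B>1$, and let $\eta$ be sufficiently small in terms of $B$. For large $T$, the function $\mathcal Z$ is continuous and zero-free on $\mathbb D_\eta\times\{|\xi-B|\le B-1\}$, and holomorphic in the interior.*

*Proof.* Let $\ell_0(E)\ge cn$ be the length at $\lambda=0$. Lemma 4.1(a) gives $|\ell(E)-\ell_0(E)|\le C\eta n$. On the given disc we have $\operatorname{Re}\xi\ge1$ and $|\xi|\le2B$. So Proposition 4.2 gives
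$$|W(E)e^{-\xi\ell(E)}|\le\exp\bigl(-(1-CB\eta-o(1))\ell_0(E)\bigr).$$
As $\delta<1$, formula (2.3) shows that the series $\log\mathcal Z=-\sum_n\frac1n\operatorname{tr}\mathcal L^n_{s+\xi,u}$ converges uniformly. ∎

## 5. Zeros at a complex parameter

In this section $\lambda$ is a fixed interior point of $\mathbb D_\eta$, and constants may depend on it. Then $\tau\asymp KN$. So the series (2.2) for $\mathcal L_{s+\xi,u}$ converges for $\xi$ in any fixed disc once $T$ is large.

**Proposition 5.1.** *For large $T$, the function $\mathcal Z(\lambda,\cdot)$ has at least $n_T$ distinct zeros of size $O(1/\log T)$.*

The proof takes up the rest of this section.

### 5.1. Clusters

Let $\varrho>0$ be one tenth of the least distance between two elements of $\mathbb A$. Join positive values $a,b\in\mathbb A$ by an edge if
$$|ab-N|\le\varrho\sqrt N.$$
Two consecutive letters are *matched* if they are special and their values are joined. A *cluster* is a connected component of this graph that contains an edge.

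A value $b\ge\frac12\sqrt N$ has at most one neighbour, since any neighbour lies within $2\varrho$ of $N/b$. Every edge has such an endpoint. So each cluster is a star, a single edge or a loop.

We call the smallest value $a$ of a cluster its *hub*. It satisfies $a\le2\sqrt N$, and its neighbours satisfy $|b-N/a|\le\sqrt N/a$. There are $O(\sqrt N)$ clusters, each with $O(\sqrt N)$ values. For $pq\in\mathcal P$, the set $\{p,q\}$ is a cluster.

For consecutive letters define a penalty by
$$\pi(e,e')=\begin{cases}0&\text{if }e,e'\text{ are matched},\\ c_1K+10\log\|e\|&\text{otherwise.}\end{cases}$$
If $c_1>0$ is small enough, then every closed word satisfies
$$\log|W(E)|+\sum_\nu\bigl(\pi(e_\nu,e_{\nu+1})-1\bigr)\le0.\tag{5.1}$$
To deduce this from Proposition 4.2, we only need to consider unmatched regular positions. If $m_\nu\le N^2$, then $\tau\phi(r_\nu)\gg\tau/N\asymp K$, while $\log\|e_\nu\|=o(K)$. If $m_\nu>N^2$, then $\phi(r_\nu)\gg1+\log\|e_\nu\|$.

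### 5.2. An adapted norm

Let $\Omega$ be the disjoint union of the discs $\Omega_e=g_e(D_{j'})$. For $z\in\Omega_e$ put
$$V(z)=\sup\Bigl(\log|W_{e_1\cdots e_n}(z)|+\sum_{\nu=1}^n\bigl(\pi(e_\nu,e_{\nu+1})-1\bigr)\Bigr).$$
The supremum runs over $n\ge0$ and all words $e_1\cdots e_ne_{n+1}$ with $e_{n+1}=e$.

The word $e_1\cdots e_n$ can be closed by a non-empty word from a fixed finite set. By (F3) this changes the logarithm by $O(T)$. The last penalty can only drop if $e_n$ becomes matched, and then it was $O(K)$. So (5.1) gives $0\le V\le CT$.

Also by (F3), $V$ is Lipschitz with constant $CT$ on each $\Omega_e$. The definition gives
$$|W_e(z)|\,e^{V(g_ez)}\le e^{V(z)+1-\pi(e,e')}\qquad(z\in\Omega_{e'}).\tag{5.2}$$

Let $\mathcal B$ be the space of bounded holomorphic vector-valued functions on $\Omega$, with the norm $\|f\|=\sup|f|e^{-V}$. Formula (2.2), with $s+\xi$ in place of $s$, defines an operator $L(\xi)$ on $\mathcal B$.

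That formula maps functions on $\Omega$ to functions on the discs $D_j$. Composing it with restriction, in the two possible orders, gives $L(\xi)$ and $\mathcal L_{s+\xi,u}$. Hence $1-L(\xi)$ is invertible if and only if $\mathcal Z(\lambda,\xi)\ne0$.

Write $L=L_0+L_1$, where $L_0$ retains at $z\in\Omega_{e'}$ only the letters matched with $e'$. For $|\xi|\le4$ we have $|g_e'^{\,\xi}|\ll\|e\|^8$. So (5.2) and (F2) give
$$\|L_1(\xi)\|\ll e^{-c_1K}\qquad(|\xi|\le4).\tag{5.3}$$
The operator $L_0$ is the direct sum of a zero operator and one operator $L_{\mathfrak c}$ for each cluster $\mathfrak c$. The latter acts on the discs $\Omega_e$ whose letters have values in $\mathfrak c$. It has norm at most $T^C$ for $|\xi|\le4$.

### 5.3. The resolvent of a cluster

A cluster may contain many values, but its operator is nearly of bounded rank.

**Lemma 5.2.** *For $|\xi|\le4$ we have $L_{\mathfrak c}^5=F+R$, where $F$ and $R$ are holomorphic in $\xi$, $\operatorname{rank}F\le C$ and $\|R\|\le1/N$.*

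*Proof.* Let $a$ be the hub, and put $z_a=h_a(-\varepsilon a/N)$. For a neighbour $b$ and bounded $z$,
$$\Bigl|\frac1{b+z}-\frac aN\Bigr|\ll aN^{-3/2},\qquad\text{so}\qquad|h_ah_b(z)-z_a|\ll N^{-3/2}/a.\tag{5.4}$$
Let $\Delta$ be the disc of radius $N^{-5/4}/a$ around $z_a$. It is contained in $\Omega_e$ for each of the at most two letters $e$ of value $a$.

For $q\in\{2,3\}$, the function $L_{\mathfrak c}^qf$ on $\Delta$ is a sum over at most $T^C$ matched words $E$. The last letter of $E$ has a value $b\asymp N/a$, so $|W_E'/W_E|\ll Ta/N$. Hence $\log|W_E|$ varies on $\Delta$ by $O(TN^{-9/4})=o(1)$.

Further, $|g_E'|\ll N^{-2}$. So $V\circ g_E$ varies on $\Delta$ by $O(TN^{-13/4})=o(1)$. With (5.2) we conclude that
$$\sup_\Delta|L_{\mathfrak c}^qf|\le T^Ce^{V(z')}\|f\|\qquad\text{for every }z'\in\Delta.\tag{5.5}$$

Matched words alternate between the hub and its neighbours. So $L^5_{\mathfrak c}f(z)$ is a sum over words $E$ with values $(a,b)$ or $(a,b,a)$, in which $L^3_{\mathfrak c}f$ or $L^2_{\mathfrak c}f$ is evaluated at $g_Ez$. Define $F$ by replacing these two functions by their Taylor polynomials of degree less than $J$ at $z_a$. Then $F$ has rank $O(J)$.

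By (5.4), by (5.5) with $z'=g_Ez$, and by (5.2), the error has norm at most $T^C(CN^{-1/4})^J$. It suffices to take for $J$ a large constant. ∎

**Lemma 5.3.** *There is a set $\Xi$ of $O(\sqrt N\log T)$ points such that*
$$\|(1-L_0(\xi))^{-1}\|\le\exp\bigl(C(\log T)^2\bigr)$$
*whenever $|\xi|\le1$ and $\operatorname{dist}(\xi,\Xi)\ge T^{-3}$.*

*Proof.* For a cluster put $d(\xi)=\det(1-(1-R)^{-1}F)$. This function is holomorphic and bounded by $T^C$ on $|\xi|\le4$.

At $\xi=2$, the operator $L^5_{\mathfrak c}$ is a sum over $O(N^{3/2})$ words, each with $|g_E'|^2\ll N^{-8}$. By (5.2) it follows that $\|F(2)\|\le2/N$, and so $|d(2)|\ge\frac12$.

By Jensen's inequality, $d$ has $O(\log T)$ zeros in $|\xi|\le3$. We divide them out and apply Harnack's inequality. This gives $\log|d(\xi)|\ge-C(\log T)^2$ at all points of $|\xi|\le1$ that have distance at least $T^{-3}$ from these zeros.

Since $F$ has bounded rank, the Cayley–Hamilton theorem gives $\|(1-L_{\mathfrak c}^5)^{-1}\|\le T^C/|d|$. Multiplying by $1+L_{\mathfrak c}+\dots+L_{\mathfrak c}^4$ gives a bound of the same form for $(1-L_{\mathfrak c})^{-1}$. Let $\Xi$ consist of the zeros from all clusters. ∎

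### 5.4. Proof of Proposition 5.1

*Zeros of the decoupled operator.* Let $m=pq\in\mathcal P$ and $\mathfrak c=\{p,q\}$. On a disc $\Omega_e$ of value $p$, the operator $L_{\mathfrak c}^2$ is a single weighted composition with $h_ph_q$. At the fixed point its weight is a unitary matrix times $\exp(2u-(s+\xi)\ell(m))$. Here $2\cosh(\ell(m)/2)=m/\varepsilon-2$, so
$$\ell(m)=2\log\frac m\varepsilon-\frac{4\varepsilon}m-\frac{6\varepsilon^2}{m^2}+O(m^{-3}),\qquad\ell'(m)=\frac2m\Bigl(1-\frac{4\varepsilon}m\Bigr)^{-1/2}.$$

For real $m\in[N,N+2H]$ and $|\xi|\le1$ put $\Lambda(m,\xi)=\operatorname{Re}\bigl((s+\xi)\ell(m)-2u\bigr)$. By (3.3) and (3.4),
$$\Lambda(N,0)=o(1),\qquad\partial_m\Lambda=\frac2m\Bigl(\tau\Bigl(1-\frac Nm\Bigr)+O(K)\Bigr).\tag{5.6}$$
Since $KH^2\asymp N$, this gives $\Lambda(m,0)=O(1)$.

So for $m\in\mathcal P$ there is $\xi_m=O(1/\log T)$ at which the weight at the fixed point has the eigenvalue $1$. Evaluation at the fixed point, paired with a left eigenvector, then annihilates the range of $1-L_{\mathfrak c}^2$. Changing the sign of $f$ on the discs of value $q$ conjugates $L_{\mathfrak c}$ to $-L_{\mathfrak c}$. Hence $1-L_0(\xi_m)$ is not invertible.

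*Separation.* We have $\Lambda(m,\xi_m)=0$. On $[N+H,N+2H]$, formula (5.6) gives $\partial_m\Lambda\gg KH/N$. In the variable $\xi$, the function $\Lambda$ is Lipschitz with constant $O(\log T)$. So $|\xi_m-\xi_{m'}|\ge T^{-1/3}$ for different $m,m'\in\mathcal P$.

*Perturbation.* Around $\xi_m$ choose a circle of radius at most $1/T$ that has distance at least $T^{-3}$ from $\Xi$. Recall that $K=(\log T)^3$. By Lemma 5.3 and (5.3), on this circle
$$\|(1-L(\xi))^{-1}\|\le2\exp\bigl(C(\log T)^2\bigr).$$
If $\mathcal Z(\lambda,\cdot)$ had no zero inside the circle, the maximum principle would give the same bound at $\xi_m$. By (5.3), the operator $1-L_0(\xi_m)$ would then be invertible, which it is not. So each of these $n_T$ disjoint discs contains a zero. ∎

## 6. Return to real parameters

### 6.1. Hadamard's radii

Let $f(\xi)=\sum_lf_l\xi^l$ be holomorphic near $0$. Let $R_j\le\infty$ be the radius of the largest disc around $0$ to which $f$ extends meromorphically with at most $j$ poles, counted with multiplicity. Hadamard's theorem [Ha] states that
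$$\limsup_{l\to\infty}\bigl|\det(f_{l+a+b})_{0\le a,b<n}\bigr|^{1/l}=(R_0R_1\cdots R_{n-1})^{-1}.\tag{6.1}$$

**Lemma 6.1.** *Let $f(\lambda,\xi)$ be continuous on $\mathbb D_\eta\times\{|\xi|\le r\}$ and holomorphic in the interior. Let $\mathrm h$ be the harmonic measure on $\partial\mathbb D_\eta$ of an interior point $\lambda_0$. Then*
$$\sum_{j<n}\log R_j(\lambda_0)\ \ge\ \int\sum_{j<n}\log R_j(\lambda)\,d\mathrm h(\lambda).$$

*Proof.* The functions $l^{-1}\log|\det(f_{l+a+b}(\lambda))|$ are subharmonic and uniformly bounded above. Apply the sub-mean value inequality, Fatou's lemma and (6.1). ∎

Fix $\sigma>0$, $B>1$ and $\vartheta\in(0,1)$. Take $\eta$ as in Corollary 4.3 and $\lambda_0=i\vartheta\eta$. We apply the lemma with $n=n_T$ to
$$f(\lambda,\xi)=\frac{\partial_\xi\mathcal Z}{\mathcal Z}(\lambda,B+\xi).$$
Its poles are simple, so it counts zeros of $\mathcal Z$ without multiplicity.

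For real $\lambda=x$ we have $\mathcal Z(x,\xi)=Z_{X^x}(s+\xi,\chi_{k'})$. Here $k'$ is real, and $k'-k$ does not depend on $k$. Let $P(x,k',t)$ be the number of distinct zeros of $Z_{X^x}(\cdot,\chi_{k'})$ in the open disc of radius $B+\sigma$ around $s+B$. This disc lies in the region counted by $\mathcal N_{X^x,k'}(\sigma,3T)$. Since $s=it(1+O(1/N))$ depends linearly on $t$, we have for fixed $k'$
$$\int_T^{2T}P(x,k',t)\,dt\ll\mathcal N_{X^x,k'}(\sigma,3T).\tag{6.2}$$

We know three things about the radii.

- By Corollary 4.3, $R_j(\lambda)\ge B-1$ for all $\lambda$ and $j$.
- For real $x$ and $j\ge P(x,k',t)$, we have $R_j(x)\ge B+\sigma$.
- By Proposition 5.1, $R_j(\lambda_0)\le B+o(1)$ for $j<n_T$.

We insert these into Lemma 6.1 and average over $k$ and $t$. The average over $k$ removes the shift from $k$ to $k'$. The result is
$$\int_{-\eta}^{\eta}\int_0^4\int_T^{2T}\Bigl(1-\frac{P(x,k,t)}{n_T}\Bigr)_{\!+}\frac{dt}T\,\frac{dk}4\,d\mathrm h(x)\ \le\ Q_B+o(1),\tag{6.3}$$
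where
$$Q_B=\frac{\log\bigl(B/(B-1)\bigr)}{\log\bigl((B+\sigma)/(B-1)\bigr)}.$$
We have $Q_B<1$, and $Q_B\to1/(1+\sigma)$ as $B\to\infty$. The mass $\mathrm h_\vartheta=\mathrm h([-\eta,\eta])$ does not depend on $\eta$, and it tends to $1$ as $\vartheta\to0$.

### 6.2. Proof of Theorem A

Let $\mu(X)$ be the proportion of $k\in\mathbb R/4\mathbb Z$ for which (1.1) fails. If it fails for $(X^x,k)$, then (3.2) and (6.2) show that the innermost integral in (6.3) tends to $1$. Fatou's lemma gives
$$\int_{-\eta}^\eta\mu(X^x)\,d\mathrm h(x)\le Q_B$$
for every $X$ and all sufficiently small $\eta$.

Integrate this over a small ball $\mathcal U\subset\mathcal T$ and let $\eta\to0$. The maps $X\mapsto X^x$ tend to the identity in $C^1$, so
$$\mathrm h_\vartheta\int_{\mathcal U}\mu(X)\,dX\le Q_B\operatorname{vol}(\mathcal U).$$
Now let $\vartheta\to0$ and $B\to\infty$. Since the ball is arbitrary, $\mu(X)\le1/(1+\sigma)$ for almost every $X$.

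We apply this to all rational $\sigma$ and use the monotonicity of $\mathcal N_{X,k}$ in $\sigma$. This proves the second assertion. Letting $\sigma\to\infty$ proves the first. ∎

### 6.3. Proof of Theorem B

Take $B=2$, and choose $\vartheta$ with $\mathrm h_\vartheta>Q_2$. Choose a small ball in $\mathcal U$, and one admissible $\eta$ such that $X^x\in\mathcal U$ for all $X$ in the ball and $|x|\le\eta$. For each such $X$, formulas (6.2) and (6.3) give
$$\liminf_{T\to\infty}\frac1{Tn_T}\int_{-\eta}^\eta\int_0^4\mathcal N_{X^x,k}(\sigma,3T)\,dk\,d\mathrm h(x)\gg\mathrm h_\vartheta-Q_2>0.$$
We integrate over the ball, apply Fatou's lemma, and change variables from $X$ to $X^x$. Together with (3.2) this proves the theorem. ∎
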